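# Half a derivative of the force: the sharp threshold for Newton's equation and the semiclassical limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Newton's equation has a unique measure-preserving flow, and the Liouville equation a unique bounded solution, whenever the force is bounded and has half a derivative in the sense of $B^{1/2}_{2,\infty}$. This class contains the bounded $BV$ forces of Bouchut and Ambrosio, the $H^{3/4}$ forces of Champagnat and Jabin, and all bounded $C^{1/2}$ forces. For the corresponding potentials, quantum dynamics converges strongly to classical dynamics, and wave packets follow the flow. The exponent $1/2$ is sharp. In every dimension $d\ge2$ we construct a time-independent potential whose gradient misses $C^{1/2}$ by a power of a logarithm, and for which all these conclusions fail.

## 1. Introduction

How rough can a potential $V$ be if classical mechanics is still to emerge from $H_\hbar=-\frac{\hbar^2}2\Delta+V$ as $\hbar\to0$? The limiting equations, with $F=-\nabla V$, are
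$$\ddot x=F(t,x),\tag{N}$$
$$\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v(Ff)=0 .\tag{L}$$

### 1.1 Previous results

Lions and Paul [16] proved that Wigner measures solve (L) when $V\in C^1$. This identifies the limit when $V\in C^{1,1}$. Athanassoulis and Paul [4] studied $C^{1,\theta}$ potentials modelled on $-|x|^{1+\theta}$. They obtained strong $L^2$ asymptotics under a non-concentration condition, and exhibited wave packets that split in two at the singular point (see also [12]). The most general convergence theorems we know of are those of Ambrosio, Figalli, Friesecke, Giannoulis and Paul [3] and of Figalli, Ligabò and Paul [13]. Apart from repulsive Coulomb singularities, they require $\nabla V\in BV_{\rm loc}$, a full derivative of the force.

The obstacle is the classical problem. It is well posed almost everywhere for $F\in W^{1,1}$ (DiPerna and Lions [11]) and for $F\in BV$ (Bouchut [5], Ambrosio [2]). Time-independent forces in dimension one need no derivative [15]. In general dimension, the best result below one derivative is due to Champagnat and Jabin [7], who obtained a unique flow for time-independent $F\in H^{3/4}\cap L^\infty$. They asked whether $3/4$ is optimal, and showed that their kind of estimate needs at least half a derivative. What happens below $H^{3/4}$ is listed as open in [17, §1.5].

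Colombo, Hess-Childs and Rowan [8] recently found a threshold $1/2$ for first-order equations with *random* Hölder velocity fields. Their uniqueness theorem holds almost surely and relies on stochastic cancellations.

We determine the threshold for deterministic forces, in both the classical and the quantum problem.

### 1.2 The classical theorem

Let $F:[0,T]\times\mathbb R^d\to\mathbb R^d$ be bounded and Borel. Our hypothesis is
$$\sup_{0<|h|\le1}\frac1{|h|}\int_0^T\!\!\int_{|x|\le R}|F(t,x+h)-F(t,x)|^2\,dx\,dt<\infty\qquad\text{for every }R. \tag{H}$$
It holds for bounded forces in $L^2_tH^{1/2}_{\rm loc}$, in $L^2_tC^{1/2}_{\rm loc}$, or in $L^1_tBV_{\rm loc}$. No regularity in time is required.

A *trajectory* is a curve $\gamma\in W^{2,\infty}$ that solves (N) for a.e. $t$. Its state at time $t$ is $z_t(\gamma)=(\gamma(t),\dot\gamma(t))$. An *ensemble* is a Borel measure $\mathbb P$ on $C^1([0,T];\mathbb R^d)$ concentrated on trajectories. With $\mathcal L$ denoting Lebesgue measure on $\mathbb R^{2d}$, the ensemble is *regular* if $(z_t)_\#\mathbb P\le C\mathcal L$ for all $t$, and *incompressible* if $(z_t)_\#\mathbb P=\mathcal L$ for all $t$.

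A *regular Lagrangian flow* is a Borel choice of a trajectory from a.e. initial state, under which the image of $\mathcal L$ is a regular ensemble. Bounded solutions of (L) are distributional, and are taken weak-$*$ continuous in time.

**Theorem 1.** *Let $d\ge1$, and let $F$ be bounded and satisfy (H). There is a regular Lagrangian flow $z\mapsto\gamma_z$ with the following properties, where $\Phi_t(z)=z_t(\gamma_z)$.*

*(a) Each $\Phi_t$ preserves Lebesgue measure and is invertible up to null sets.*

*(b) Every regular ensemble is concentrated on the curves $\gamma_z$. In particular, the regular Lagrangian flow is unique.*

*(c) For every $f_0\in L^\infty(\mathbb R^{2d})$, the only bounded solution of (L) with datum $f_0$ is $f_0\circ\Phi_t^{-1}$.*

### 1.3 The semiclassical limit

Call a continuous potential $V:\mathbb R^d\to(-\infty,+\infty]$ *admissible* if:

- $V$ is bounded below, and $\mathcal O=\{V<\infty\}$ has full measure;
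- $V$ is locally Lipschitz in $\mathcal O$, and $\nabla V$ is bounded on each sublevel set;
- $\nabla V$ satisfies (H) locally in $\mathcal O$.

Every bounded Lipschitz potential in $H^{3/2}_{\rm loc}$ or $C^{1,1/2}_{\rm loc}$ is admissible. So are the potentials of [3], including their Coulomb part. Let $H_\hbar$ be any self-adjoint extension of $-\frac{\hbar^2}2\Delta+V$ from $C_c^\infty(\mathcal O)$.

The Wigner function of an operator $\rho$ is
$$W[\rho](x,v)=(2\pi)^{-d}\int e^{-iy\cdot v}\rho\big(x+\tfrac\hbar2y,\,x-\tfrac\hbar2y\big)\,dy .$$
We have $\|W[\rho]\|_{L^2}=(2\pi\hbar)^{-d/2}\|\rho\|_{HS}$. Hence conjugation by $e^{-itH_\hbar/\hbar}$ defines a unitary group $\mathcal U_\hbar(t)$ on $L^2(\mathbb R^{2d})$, the propagator of the Wigner equation.

To define *wave packets*, take any density matrices $\rho^\hbar$, pure or mixed, with $W[\rho^\hbar]\to\delta_0$ in distributions. Translate them to $z$ in phase space. The Husimi measure of the translated state at time $t$ is the probability measure
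$$\mu^\hbar_{z,t}=G_\hbar*\mathcal U_\hbar(t)\big(W[\rho^\hbar](\cdot-z)\big),\qquad G_\hbar(z)=(\pi\hbar)^{-d}e^{-|z|^2/\hbar}.$$

**Theorem 2.** *An admissible potential has an a.e. invertible, measure-preserving flow $\Phi_t$, and the following hold as $\hbar\to0$.*

*(a) For every $f\in L^2(\mathbb R^{2d})$, $\mathcal U_\hbar(t)f\to f\circ\Phi_t^{-1}$ strongly in $L^2$, locally uniformly in $t\in\mathbb R$.*

*(b) If density matrices $\rho^\hbar$ satisfy $\operatorname{tr}(\rho^\hbar)^2\le C\hbar^d$ and $W[\rho^\hbar]\to f_0$ in distributions, then their Wigner functions at time $t$ converge weakly to $f_0\circ\Phi_t^{-1}$.*

*(c) For any wave packets, any $t$, and any $R,\varepsilon>0$,*
$$\int_{|z|\le R}\mu^\hbar_{z,t}\big(\{z':|z'-\Phi_t(z)|>\varepsilon\}\big)\,dz\to0 .$$

### 1.4 Sharpness

**Theorem 3.** *Let $d\ge2$. There is a bounded Lipschitz potential $V\in C^1(\mathbb R^d)$, smooth off a hyperplane, with*
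$$|\nabla V(x+h)-\nabla V(x)|\le C|h|^{1/2}\log^9(1/|h|)\qquad(|h|\le\tfrac12), \tag{1.1}$$
*for which the following hold. Here $U,U'\subset\mathbb R^{2d}$ are suitable bounded nonempty open sets, and $\Pi:U'\to U$ is a continuous measure-preserving map.*

*(a) A trajectory leads from $z\in U$ at time $0$ to $z'$ at time $5$ if and only if $z'\in U'$ and $\Pi(z')=z$. In the disintegration $\mathcal L|_{U'}=\int_U\nu_z\,dz$ along $\Pi$, the measure $\nu_z$ has no atoms for a.e. $z$.*

*(b) There is no regular Lagrangian flow on $[0,5]$. Every nonzero bounded $f_0\ge0$ supported in $U$ is the datum of infinitely many bounded nonnegative solutions of (L).*

*(c) For $f\in L^2(U)$, $\mathcal U_\hbar(5)f\to1_{U'}\,f\circ\Pi$ strongly. However, there is a nonzero $g\in L^2(U')$ with $\mathcal U_\hbar(-5)g\rightharpoonup0$.*

*(d) For no wave packets and no sequence $\hbar_j\to0$ do the measures $\mu^{\hbar_j}_{z,5}$ converge to point masses on a positive-measure set of $z\in U$. For a.e. $z\in U$, there are density matrices whose Wigner functions converge to $\delta_z$ at time $0$ and to $\nu_z$ at time $5$.*

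This force belongs to $C^s\cap H^s_{\rm loc}$ for every $s<1/2$. So for $d\ge2$, on both the Hölder and the Sobolev scale, the conclusions of Theorems 1 and 2 hold throughout the class of bounded forces of regularity $s$ **if and only if $s\ge1/2$**. Below the threshold, the splitting found in [4] at one point can occur at almost every point of an open set, into a continuum of branches.

As usual in DiPerna–Lions theory, uniqueness in Theorem 1 is among regular ensembles. We do not claim that a.e. initial state has only one trajectory, and we give no rate in $\hbar$.

### 1.5 Method

Integration along straight lines gains half a derivative on average. This is the dual form of velocity averaging [14]. We need the same gain along true trajectories, which seems to require the very regularity of the flow that we want to prove.

We break this circle by induction on the length of the time interval. Adding a small random affine function to a trajectory makes the contributions of separated time intervals exactly orthogonal. Stability on that interval lets us replace the shifted curve by a true trajectory, and incompressibility ensures that this trajectory again has the original law. The resulting averaging estimate gives stability on longer intervals.

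Using oscillation along trajectories is the idea of [7]; see also [6]. The form of the stability estimate follows Crippa and De Lellis [9]. The counterexample uses one scale at a time, as in [1, 8, 10].

## 2. Reduction to a stability estimate

We use Ambrosio's superposition principle [2]. We recall its proof because our solutions may have infinite mass.

**Lemma 2.1.** *Let $F$ be bounded and let $h\ge0$ be a bounded solution of (L). There is an ensemble with $(z_t)_\#\mathbb Q=h_t\mathcal L$ for all $t$.*

*Proof.* Let $b=(v,F)$, and let $\varrho_\varepsilon$ be a mollifier in $z$ supported in the ball of radius $\varepsilon\le1$. Set
$$h^\varepsilon=(h+\varepsilon)*\varrho_\varepsilon,\qquad b^\varepsilon=\frac{((h+\varepsilon)b)*\varrho_\varepsilon}{h^\varepsilon}.$$
The field $b^\varepsilon$ is smooth in $z$, with $|b^\varepsilon_x-v|\le\varepsilon$ and $|b_v^\varepsilon|\le\|F\|_\infty$. Its flow is global and transports $h_0^\varepsilon$ to $h^\varepsilon_t$.

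This flow defines a measure $\mathbb Q^\varepsilon$ on the space of Lipschitz curves $(x(t),v(t))$ with $|\dot x-v|\le1$ and $|\dot v|\le\|F\|_\infty$. That space is locally compact, and its evaluation maps are proper. So a subsequence converges vaguely to a measure $\mathbb Q$ with marginals $h_t\mathcal L$, concentrated on curves with $\dot x=v$.

Let $0\le\theta\le1$ be a continuous compactly supported function on the space of curves, and let $\tilde F$ be continuous. For a ball $B$ depending only on $\theta$,
$$\int\theta\,\Big|v(t)-v(0)-\int_0^t\tilde F(s,x(s))\,ds\Big|\,d\mathbb Q\le\lim_{\varepsilon\to0}\int_0^T\!\!\int_B|b_v^\varepsilon-\tilde F|\,h^\varepsilon=\int_0^T\!\!\int_B|F-\tilde F|\,h .$$
Replacing $\tilde F$ by $F$ on the left costs at most the same amount. Now let $\tilde F\to F$ in $L^1_{\rm loc}$. ∎

By rescaling time and space, we may assume $T=1$ and $|F|\le\frac12$.

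**Theorem 4.** *Assume (H) and fix $R$. For all large integers $J$ and every incompressible ensemble $\mathbb P$, there is a set $E$ with $\mathbb P(E)\le CJ^{-1/50}$ such that*
$$\sup_{0\le t\le1}|\gamma(t)-\gamma'(t)|\le\exp(J^{0.99})\big(|z_0(\gamma)-z_0(\gamma')|+2^{-J}\big)$$
*for all trajectories $\gamma,\gamma'\notin E$ with $|z_0(\gamma)|,|z_0(\gamma')|\le R$.*

*Proof of Theorem 1 from Theorem 4.* Lemma 2.1 with $h=1$ gives an incompressible ensemble. Let $\mathbb P=\int\mathbb P_z\,dz$ be any such ensemble, disintegrated along $z_0$.

Under $\int_{|z|\le R}\mathbb P_z\otimes\mathbb P_z\,dz$, the pairs with $\sup|\gamma-\gamma'|>\exp(J^{0.99})2^{-J}$ have measure at most $CJ^{-1/50}$. Letting $J\to\infty$ shows that $\mathbb P_z=\delta_{\gamma_z}$ for a.e. $z$. Since the average of two incompressible ensembles is incompressible, $\mathbb P$ is unique. The same argument with time reversed on $[0,t]$ shows that $z_0$ is a.e. a function of $z_t$. This proves (a).

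Let $\mathbb Q$ be a regular ensemble, normalized so that its marginal densities satisfy $h_t\le1$. Adding the ensemble that Lemma 2.1 associates with $1-h$ gives an incompressible ensemble. Hence $\mathbb Q\le\mathbb P$, which proves (b).

For (c), add a constant to make the solution nonnegative, and apply Lemma 2.1 and (b). ∎

## 3. Proof of Theorem 4

Constants may depend on $d,R,F$, but never on $J$, $\mathbb P$, or the frequency and time scales. Put
$$\kappa=\tfrac1{300},\qquad q=2-6\kappa=1.98 .$$
Choose powers of two $N$ and $\tau$ with
$$J^{0.55}\le N<2J^{0.55},\qquad \tfrac12J^{-1.35}<\tau\le J^{-1.35}.$$
All time scales $\sigma$ below are powers of two with $\sigma\le\tau$. They are as small as needed once $J$ is large.

Let $\mathcal D_\sigma$ be the family of intervals $I=[t_I,t_I+\sigma]\subset[0,1]$ with $t_I\in\frac\sigma2\mathbb Z$. Each has three *children* in $\mathcal D_{\sigma/2}$: its left, middle and right halves. Each child has at most two parents.

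### 3.1 Two norms

For $\phi\in H^1(I)$ and $u\in L^1(I)$, scalar or vector valued, define
$$\|\phi\|_I=\sup_I|\phi|+\sigma^{1/2}\|\dot\phi\|_{L^2(I)},\qquad [u]_I=\sup\Big\{\Big|\int_I\phi u\Big|:\ \phi\text{ scalar},\ \|\phi\|_I\le1\Big\}.$$
The first norm is submultiplicative and decreases under restriction. Hence $[\phi u]_I\le\|\phi\|_I[u]_I$, and $[u]_I\le\sum_S[u]_S$ for any partition of $I$ into intervals $S$. Also $[u]_I\le\|u\|_{L^1(I)}$.

The cosine coefficients of $\phi$ on $I$ satisfy $\sum(1+n^2)|\phi_n|^2\le C\|\phi\|_I^2$. Therefore
$$[u]_I^2\le C\sum_{n\ge0}\frac1{1+n^2}\Big|\int_Iu(t)\cos\frac{\pi n(t-t_I)}\sigma\,dt\Big|^2. \tag{3.1}$$

If $e(t_I)=\dot e(t_I)=0$, then
$$\|e\|_I\le C\sigma[\ddot e]_I,\qquad |\dot e(t_I+\sigma)|\le[\ddot e]_I. \tag{3.2}$$
For the first bound, write $\int_I\dot e\,\psi=\int_I\ddot e\,\Psi$ with $\Psi(t)=\int_t^{t_I+\sigma}\psi$, and use $\|\Psi\|_I\le2\sigma^{1/2}\|\psi\|_{L^2}$. For the second, take $\phi=1$.

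Let $g\in L^2([0,1]\times\mathbb R^d)$ have spatial Fourier support in $\{|\xi|\le2\lambda\}$. We write $\|g\|_{2,I}$ for its norm in $L^2(I\times\mathbb R^d)$. For a curve $c$, write $g(c)$ for the function $t\mapsto g(t,c(t))$, and set
$$a_I(g;c)=\sum_{\alpha\in\mathbb N^d}\frac{\lambda^{-|\alpha|}}{\alpha!}\,[(\partial_x^\alpha g)(c)]_I .$$
By Bernstein's inequality, the Taylor series of $g(c+e)$ in powers of $e$ converges in $L^1(I)$. It gives
$$[g(c+e)-g(c)]_I\le\lambda\|e\|_I\;a_I(g;c)\qquad\text{if }\lambda\|e\|_I\le1 . \tag{3.3}$$

### 3.2 Averaging constants

Fix $\lambda\ge2$. Let $\mathcal G_\lambda$ be the space of real $g\in L^2([0,1]\times\mathbb R^d)$ with spatial Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$. For a finite measure $\mu$ on curves, let $K_I(\mu)$ be the least $K$ such that
$$\int\Big|\int_Ig(c)\,dt\Big|^2d\mu(c)\le K^2\lambda^{-1}\|g\|_{2,I}^2\qquad\text{for all }g\in\mathcal G_\lambda .$$

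The space $\mathcal G_\lambda$ is stable under multiplication by bounded functions of time. So $K_S(\mu)\le K_I(\mu)$ for $S\subset I$. Moreover, (3.1) and the bound $\|\partial^\alpha g\|_{2,I}\le(2\lambda)^{|\alpha|}\|g\|_{2,I}$ give
$$\|a_I(g;\cdot)\|_{L^2(\mu)}\le CK_I(\mu)\,\lambda^{-1/2}\|g\|_{2,I}. \tag{3.4}$$
Combining (3.3) and (3.4) yields the following.

**Lemma 3.1.** *Suppose $\mu$ and $\mu'$ are the marginals of a measure on pairs $(c,c')$ with $\lambda\|c'-c\|_I\le\varepsilon\le1$. Then $K_I(\mu')\le(1+C\varepsilon)K_I(\mu)$.*

Fix an even Schwartz probability density $w$ on $\mathbb R^{2d}$ whose Fourier transform is supported in the unit ball. Let $\mathbb L_I$ be the law of the random affine function
$$\ell(t)=\lambda^{-1}\sigma^{-\kappa}\Big(p+\frac{t-t_I}\sigma\,p'\Big),\qquad (p,p')\text{ with density }w .$$
Since $w$ decays rapidly,
$$\mathbb L_I\big(\lambda\|\ell\|_I>\sigma^{-2\kappa}\big)\le C\sigma^3. \tag{3.5}$$
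Let $\mu*\mathbb L_I$ be the image of $\mu\otimes\mathbb L_I$ under $(c,\ell)\mapsto c+\ell$.

**Lemma 3.2.** *If $K_{I'}(\mu)\le K$ for the three children $I'$ of $I\in\mathcal D_\sigma$, then $K_I(\mu*\mathbb L_I)\le(1+C\sigma^\kappa)K$.*

*Proof.* Fix $g\in\mathcal G_\lambda$. For an interval $S\subset I$, put $X_S=\int_Sg(c+\ell)\,dt\in L^2(\mu\otimes\mathbb L_I)$. For fixed $\ell$, the function $g(t,x+\ell(t))$ lies in $\mathcal G_\lambda$ and has the same norms as $g$. So
$$\|X_S\|^2\le K^2\lambda^{-1}\|g\|_{2,S}^2\qquad\text{if $S$ lies in a child of $I$.} \tag{3.6}$$

Next let $t=t_I+\theta\sigma$ and $t'=t_I+\theta'\sigma$ be in $I$. For any $x,x'$, the average
$$\int g(t,x+\ell(t))\,g(t',x'+\ell(t'))\,d\mathbb L_I(\ell)$$
is a Fourier integral in $(\xi,\xi')$ whose integrand contains the factor
$$\hat g(t,\xi)\,\overline{\hat g(t',\xi')}\;\hat w\big(\lambda^{-1}\sigma^{-\kappa}(\xi-\xi',\ \theta\xi-\theta'\xi')\big).$$
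Where this factor is nonzero, $|\theta-\theta'||\xi|\le2\lambda\sigma^\kappa$, and hence $|\theta-\theta'|\le\delta:=4\sigma^\kappa$. Thus $X_S\perp X_{S'}$ whenever $\operatorname{dist}(S,S')\ge\delta\sigma$. We may assume $\delta\le1/8$.

By averaging, choose $t_1\in t_I+\sigma[\frac14,\frac38]$ and $t_2\in t_I+\sigma[\frac58,\frac34]$ with
$$\|g\|^2_{2,[t_i-\delta\sigma,\,t_i+\delta\sigma]}\le16\delta\,\|g\|_{2,I}^2 .$$
These two points cut $I$ into three intervals, each contained in a child. Expand $\|X_I\|^2$ accordingly. By orthogonality, the cross terms reduce to
$$2\sum_{i=1,2}\big\langle X_{[t_i-\delta\sigma,t_i]},X_{[t_i,t_i+\delta\sigma]}\big\rangle .$$
Now (3.6) gives $\|X_I\|^2\le(1+32\delta)K^2\lambda^{-1}\|g\|^2_{2,I}$. ∎

### 3.3 Comparing two trajectories

Choose $R'$ so that trajectories with $|z_0|\le R$ satisfy $|z_t|\le R'-1$ on $[0,1]$. Let $\chi\in C_c^\infty(\mathbb R^d)$ equal $1$ on $\{|x|\le R'+1\}$. Take a Littlewood–Paley decomposition $\chi F=\sum_{k\ge0}F_k$, where $F_0$ has Fourier support in $\{|\xi|\le2\}$ and the components of $F_k$ lie in $\mathcal G_{2^k}$ for $k\ge1$. Hypothesis (H) gives
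$$\|F_k\|_{2,[0,1]}\le C2^{-k/2}. \tag{3.7}$$
By incompressibility, $(\chi F)(\gamma)=\sum_kF_k(\gamma)$ in $L^1(0,1)$ for $\mathbb P$-a.e. $\gamma$. We discard the remaining null set and later include it in $E$.

For $I\in\mathcal D_\sigma$, define the sets of trajectories
$$\Gamma_I=\{|z_{t_I}|\le R'-\sigma^{1/2}\},\qquad\Gamma_I^+=\{|z_{t_I}|\le R'-0.9\,\sigma^{1/2}\}.$$
They have measure at most $C$. A trajectory in $\Gamma_I^+$ moves by $O(\sigma)$ in phase space during $I$. So it stays in $\{\chi=1\}$ during $I$, and
$$\Gamma_I^+\subset\Gamma_S\qquad\text{if }S\subset I,\ |S|\le\sigma/2 . \tag{3.8}$$

Let $a_{k,I}(\gamma)=a_I(F_k;\gamma)$, defined with $\lambda=2^k$. Set
$$\Lambda_\sigma=2^J/\sigma,\qquad M_I(\gamma)=\sum_{k\ge0}\min(2^k,\Lambda_\sigma)\,a_{k,I}(\gamma).$$
The quantity $M_I$ plays the role of $\int_I|\nabla F(\gamma)|\,dt$. Define the bad sets and their total measure by
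$$B_I=\{\gamma\in\Gamma_I^+:\ \sigma M_I(\gamma)>\sigma^{3\kappa}\},\qquad\beta(\sigma)=\sum_{I\in\mathcal D_\sigma}\mathbb P(B_I).$$

**Lemma 3.3.** *Let $\gamma,\gamma'\in\Gamma_I^+\setminus B_I$ and $\bar M=M_I(\gamma)+M_I(\gamma')$. Write $\gamma'-\gamma=\ell+e$, where $\ell$ is affine and $e(t_I)=\dot e(t_I)=0$. Then*
$$\sigma^{-1}\|e\|_I+|\dot e(t_I+\sigma)|\le C\bar M\big(\|\ell\|_I+\Lambda_\sigma^{-1}\big).$$

*Proof.* Let $r=\|\gamma'-\gamma\|_I+\Lambda_\sigma^{-1}$. If $2^kr\le1$, then $2^k\le\Lambda_\sigma$, and (3.3) gives
$$[F_k(\gamma')-F_k(\gamma)]_I\le2^kr\,a_{k,I}(\gamma).$$
If $2^kr>1$, the left side is at most $a_{k,I}(\gamma)+a_{k,I}(\gamma')$, and $1\le r\min(2^k,\Lambda_\sigma)$. Summing over $k$,
$$[\ddot e]_I\le\bar Mr\le\bar M\big(\|\ell\|_I+\Lambda_\sigma^{-1}+C\sigma[\ddot e]_I\big).$$
Since $\sigma\bar M\le2\sigma^{3\kappa}$, the last term can be absorbed. Conclude by (3.2). ∎

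### 3.4 Stability implies averaging

**Proposition 3.4.** *Let $2\le\lambda\le\Lambda_\sigma$. For $I\in\mathcal D_\sigma$ there are Borel weights $0\le m_{\lambda,I}\le1_{\Gamma_I}$ with*
$$K_I(m_{\lambda,I}\mathbb P)\le C .$$
*The lost mass $D_\lambda(\sigma)=\sum_{I\in\mathcal D_\sigma}\int_{\Gamma_I}(1-m_{\lambda,I})\,d\mathbb P$ vanishes if $\lambda\sigma^2\le1$. Otherwise*
$$D_\lambda(\sigma)\le2D_\lambda(\sigma/2)+2\beta(\sigma)+C\sigma^2. \tag{3.9}$$

*Proof.* Fix $\lambda$ and drop it from the notation. We construct the weights for increasing $\sigma$.

*Case $\lambda\sigma^2\le1$.* Take $m_I=1_{\Gamma_I}$. For $g\in\mathcal G_\lambda$, Plancherel's theorem and Schur's test give
$$\iint e^{-|v|^2}\Big|\int_Ig(t,x+(t-t_I)v)\,dt\Big|^2dx\,dv=c_d\int\!\!\iint_{I\times I}\hat g(t,\xi)\overline{\hat g(t',\xi)}\,e^{-|t-t'|^2|\xi|^2/4}\,dt\,dt'\,d\xi\le\frac C\lambda\|g\|_{2,I}^2 .$$
By incompressibility, the measure describing the tangent lines at time $t_I$ of the trajectories in $\Gamma_I$ therefore has $K_I\le C$. Since $|F|\le\frac12$, each trajectory is within $\sigma^2\le1/\lambda$ of its tangent line in the norm $\|\cdot\|_I$. Lemma 3.1 gives $K_I(m_I\mathbb P)\le C$.

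*Case $\lambda\sigma^2>1$.* Let $\bar m$ be the minimum of the weights of the three children of $I$. Let $K$ be the largest of their averaging constants.

Disintegrate $\mathbb P=\int\mathbb P^I_z\,dz$ along $z_{t_I}$. Define a measure on triples $(\gamma,\ell,\gamma')$ by
$$d\pi=\int\mathbb P^I_z(d\gamma)\;\mathbb L_I(d\ell)\;\mathbb P^I_{z+z_{t_I}(\ell)}(d\gamma')\;dz .$$
Lebesgue measure is translation invariant, so both $(\gamma,\ell)$ and $(\gamma',\ell)$ have law $\mathbb P\otimes\mathbb L_I$. Let
$$\mathcal A=\{\gamma'\in\Gamma_I,\ \ \lambda\|\ell\|_I\le\sigma^{-2\kappa},\ \ \gamma\notin B_I,\ \ \gamma'\notin B_I\}.$$
Define $m_I\mathbb P$ to be the $\gamma'$-marginal of $\bar m(\gamma)1_{\mathcal A}\,\pi$. Then $0\le m_I\le1_{\Gamma_I}$.

The first two conditions in $\mathcal A$ already imply $\gamma\in\Gamma_I^+$, because
$$|z_{t_I}(\ell)|\le\|\ell\|_I/\sigma\le\sigma^{1-2\kappa}\le0.1\,\sigma^{1/2}.$$
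So Lemma 3.3 applies on $\mathcal A$. Using $\lambda\le\Lambda_\sigma$, it gives
$$\lambda\|\gamma'-(\gamma+\ell)\|_I\le C\sigma^{3\kappa}(\sigma^{-2\kappa}+1)\le C\sigma^\kappa .$$
Under $\bar m(\gamma)1_{\mathcal A}\pi$, the law of $\gamma+\ell$ is at most $(\bar m\mathbb P)*\mathbb L_I$. Lemmas 3.2 and 3.1 now yield
$$K_I(m_I\mathbb P)\le(1+C\sigma^\kappa)K .$$
The product of these factors over dyadic $\sigma$ converges, so the averaging constants stay bounded.

Finally,
$$\int_{\Gamma_I}(1-m_I)\,d\mathbb P=\int_{\gamma'\in\Gamma_I}\big(1-\bar m(\gamma)1_{\mathcal A}\big)\,d\pi\le C\sigma^3+2\mathbb P(B_I)+\int_{\Gamma_I^+}(1-\bar m)\,d\mathbb P,$$
by (3.5). By (3.8), the last integral is at most the sum of the masses lost by the three children. Summing over $I$ gives (3.9). ∎

### 3.5 Averaging implies stability

**Proposition 3.5.** *Let $J$ be large and $2^{-J}\le\sigma\le\tau$. Then $\beta(\sigma)\le J^{2.6}\sigma^q$. Moreover, there are sets $E_I$ with*
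$$\sum_{I\in\mathcal D_\sigma}\mathbb P(E_I)\le\tfrac12J^{2.6}\sigma^q,\qquad\sum_{I\in\mathcal D_\sigma}\int_{\Gamma_I^+\setminus E_I}M_I^2\,d\mathbb P\le CJ^2N. \tag{3.10}$$

*Proof.* We argue by induction on $\sigma$. Assume the bound on $\beta(s)$ for $2^{-J}\le s<\sigma$; this is vacuous when $\sigma=2^{-J}$.

For $k\ge1$, let
$$s_k=\min(\sigma/N,\ 2^{J-k}).$$
Then $2^k\le\Lambda_{s_k}$, so Proposition 3.4 applies at frequency $2^k$ and scale $s_k$.

If $k\ge2J$, then $2^ks_k^2\le1$ and $D_{2^k}(s_k)=0$. If $k<2J$, iterating (3.9) involves only scales $s\le s_k$ with $2^ks^2>1$, and these satisfy $s>2^{-J}$. The induction hypothesis gives
$$D_{2^k}(s_k)\le CJ^{2.6}\sum_{n\ge0}2^n(2^{-n}s_k)^q\le CJ^{2.6}(\sigma/N)^q .$$

Let $\mathcal S_k(I)$ be the partition of $I$ into intervals of length $s_k$. Let $E_I$ be the set of $\gamma\in\Gamma_I^+$ such that $m_{2^k,S}(\gamma)<\frac12$ for some $k\ge1$ and some $S\in\mathcal S_k(I)$. Each $S$ occurs for at most two intervals $I$. By (3.8),
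$$\sum_I\mathbb P(E_I)\le4\sum_{1\le k<2J}D_{2^k}(s_k)\le CJN^{-q}\cdot J^{2.6}\sigma^q .$$
Since $N^q\ge J^{1.089}$, the first bound in (3.10) follows.

Subadditivity gives $a_{k,I}^2\le(\sigma/s_k)\sum_{S\in\mathcal S_k(I)}a_{k,S}^2$. On $\Gamma_I^+\setminus E_I$ all the relevant weights are at least $\frac12$. So (3.4), Proposition 3.4 and (3.7) yield
$$\sum_I\int_{\Gamma_I^+\setminus E_I}a_{k,I}^2\,d\mathbb P\le C\frac\sigma{s_k}\,2^{-k}\|F_k\|_{2,[0,1]}^2\le C2^{-2k}\max\Big(N,\frac{2^k}{\Lambda_\sigma}\Big).$$
For $k=0$, the final bound follows directly from $[u]_I\le\|u\|_{L^1(I)}$ and incompressibility. Minkowski's inequality and $\Lambda_\sigma\le2^{2J}$ now give
$$\Big(\sum_I\int_{\Gamma_I^+\setminus E_I}M_I^2\,d\mathbb P\Big)^{1/2}\le C\sum_{k\ge0}\min\Big(1,\frac{\Lambda_\sigma}{2^k}\Big)\Big(N^{1/2}+\Big(\frac{2^k}{\Lambda_\sigma}\Big)^{1/2}\Big)\le CJN^{1/2}.$$
This is the second bound in (3.10). By Chebyshev's inequality,
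$$\beta(\sigma)\le\tfrac12J^{2.6}\sigma^q+CJ^2N\sigma^{2-6\kappa}\le J^{2.6}\sigma^q .$$
The largeness required of $J$ does not depend on $\sigma$, so the induction closes. ∎

### 3.6 Conclusion

Partition $[0,1]$ into the intervals $I_i=[i\tau,(i+1)\tau]$. Trajectories with $|z_0|\le R$ lie in every $\Gamma^+_{I_i}$. Remove all the sets $E_{I_i}$ and $B_{I_i}$, whose total measure is at most $2J^{2.6}\tau^q\le2J^{-0.073}$.

On the remaining trajectories with $|z_0|\le R$, Cauchy–Schwarz and (3.10) give
$$\int\sum_iM_{I_i}\,d\mathbb P\le C\tau^{-1/2}JN^{1/2}\le CJ^{1.95}.$$
After removing a further set of measure at most $CJ^{-1/50}$, we have $\sum_iM_{I_i}\le J^{1.97}$. Let $E$ be the union of all the removed sets.

Take $\gamma,\gamma'$ as in Theorem 4, and put
$$y=\gamma'-\gamma,\qquad L=J^{0.985},\qquad Q_i=|y(i\tau)|+L^{-1}|\dot y(i\tau)|+2^{-J}.$$
Since $\tau L\le1$, the tangent line $\ell$ of $y$ at time $i\tau$ satisfies $\|\ell\|_{I_i}+\Lambda_\tau^{-1}\le2Q_i$. Lemma 3.3 gives $\sup_{I_i}|y|\le CQ_i$ and
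$$Q_{i+1}\le\Big(1+\tau L+\frac CL\big(M_{I_i}(\gamma)+M_{I_i}(\gamma')\big)\Big)Q_i .$$
Hence
$$\sup|y|\le C\exp\big(L+CJ^{1.97}/L\big)\,Q_0\le\exp(J^{0.99})\,Q_0 .$$
This proves Theorem 4, and with it Theorem 1. ∎

## 4. Proof of Theorem 2

### 4.1 The flow of an admissible potential

Let $\mathcal E=\frac12|v|^2+V$. Let $V_n=\eta_n(V)$, where $\eta_n$ is smooth, nondecreasing, equal to the identity below $n$, and constant above $n+1$. The force $-\nabla V_n$ is bounded and satisfies (H). Theorem 1, applied in both time directions, gives its flow $\Phi^n_t$.

For $\zeta\in C_c^\infty((-\infty,n))$, the function $\zeta(\mathcal E)$ is Lipschitz and is annihilated by $v\cdot\nabla_x-\nabla V\cdot\nabla_v$. So if $f$ is a bounded solution of (L) on $\mathcal O\times\mathbb R^d$, then $\zeta(\mathcal E)f$ is a bounded solution for $V_n$ on the whole space.

Taking $f=1$ in Theorem 1(c) shows that $\Phi^n_t$ preserves the set $\{\mathcal E<n\}$ and conserves $\mathcal E$ there. By Theorem 1(b), the flows $\Phi^m_t$ with $m\ge n$ agree on this set. They define an a.e. invertible measure-preserving flow $\Phi_t$. Taking general $f$ shows that every bounded solution on $\mathcal O\times\mathbb R^d$ equals $f_0\circ\Phi_t^{-1}$.

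### 4.2 Weak limits

The next lemma follows the arguments of [16, 3]. It does not use (H).

**Lemma 4.1.** *Let $V$ satisfy the first two admissibility conditions, and let $0\le f\in L^2\cap L^\infty$. Every sequence $\hbar\to0$ has a subsequence along which $\mathcal U_\hbar(t)f$ converges weakly in $L^2$, locally uniformly in $t$. The limit is a bounded nonnegative solution of (L) on $\mathcal O\times\mathbb R^d$ with datum $f$.*

*Proof.* Let $u_\hbar(t,x,y)=\int e^{iy\cdot v}(\mathcal U_\hbar(t)f)(x,v)\,dv$. These functions are bounded in $L^2_{x,y}$. On any compact subset of $\mathcal O\times\mathbb R^d$, for small $\hbar$, the von Neumann equation reads
$$\partial_tu_\hbar=i\nabla_x\cdot\nabla_yu_\hbar-i\,\frac{V(x+\hbar y/2)-V(x-\hbar y/2)}\hbar\,u_\hbar .$$
The difference quotient is locally bounded and converges a.e. to $y\cdot\nabla V(x)$. This gives weak equicontinuity in time and allows passage to the limit. The limiting equation is the Fourier transform of (L) in $v$.

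For the bounds, let $\psi_z$ be the Gaussian coherent state at $z$. The operator with Wigner function $G_\hbar*f$ is $\int f(z)|\psi_z\rangle\langle\psi_z|\,dz$. It lies between $0$ and $(2\pi\hbar)^d\|f\|_\infty$, and unitary conjugation preserves these inequalities. Also
$$G_\hbar*W[\rho](z)=(2\pi\hbar)^{-d}\langle\psi_z,\rho\psi_z\rangle .$$
Hence $0\le G_\hbar*\mathcal U_\hbar(t)(G_\hbar*f)\le\|f\|_\infty$. This function has the same weak limits as $\mathcal U_\hbar(t)f$. ∎

### 4.3 Strong convergence and wave packets

Let $0\le f\in L^2\cap L^\infty$. By §4.1, the only possible limit in Lemma 4.1 is $f_t=f\circ\Phi_t^{-1}$. The curve $f_t$ is weakly continuous with constant norm, so it is continuous in $L^2$. Therefore
$$\|\mathcal U_\hbar(t)f-f_t\|_2^2=2\|f\|_2^2-2\operatorname{Re}\langle\mathcal U_\hbar(t)f,f_t\rangle\to0$$
locally uniformly in $t$. Linearity and density give (a).

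The limit operators are unitary, so the adjoints also converge strongly. The Wigner functions in (b) are bounded in $L^2$, and (b) follows.

For wave packets and real $f,\varphi\in C_c^\infty(\mathbb R^{2d})$, we have
$$\int f(z)\Big(\int\varphi\,d\mu^\hbar_{z,t}\Big)dz=\big\langle\mathcal U_\hbar(t)(f*W[\rho^\hbar]),\,G_\hbar*\varphi\big\rangle. \tag{4.1}$$
The Fourier transform of $W[\rho^\hbar]$ is the expectation of a unitary operator, so it is bounded by $1$. Thus $\|f*W[\rho^\hbar]\|_2\le\|f\|_2$. Since $f*W[\rho^\hbar]\to f$ in distributions, it converges strongly in $L^2$.

By (a), the functions $z\mapsto\int\varphi\,d\mu^\hbar_{z,t}$ converge weak-$*$ in $L^\infty$ to $\varphi\circ\Phi_t$. Applying this to $\varphi$ and $\varphi^2$ gives
$$\int_{|z|\le R}\int|\varphi(z')-\varphi(\Phi_tz)|^2\,d\mu^\hbar_{z,t}(z')\,dz\to0 .$$
Take for $\varphi$ a cutoff equal to $1$ on $\{|z'|\le R_1\}$, and its products with the coordinate functions. This proves (c) on the set where $|\Phi_tz|\le R_1$. Finally let $R_1\to\infty$. ∎

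## 5. Proof of Theorem 3

The notation of Section 3 is no longer in use.

### 5.1 The potential

Fix $\chi\in C_c^\infty((-2,2))$ with $\chi=1$ on $[-1,1]$. For $n\ge n_0$, put
$$\lambda_n=2^n,\qquad\tau_n=n^{-8},\qquad A_n=n^92^{-n/2},\qquad\delta_n=A_n(\tau_n/\lambda_n)^{1/2}=n^52^{-n}.$$
Let $r_n\in[1,2]$ and $\omega_n\in[0,2\pi]$ be independent uniform random variables. Define
$$V_n(x)=\frac{A_n}{\lambda_n}\,\chi\Big(\frac{x_1-1/n}{\tau_n}\Big)\cos\big(\lambda_nr_n\phi_n(x)+\omega_n\big),\qquad\phi_n(x)=x_2-\frac{(x_1-1/n)^2}{2\tau_n}.$$
Set $V=\sum_{n\ge n_0}V_n$ and $V^N=\sum_{n_0\le n\le N}V_n$. We will show that almost every realization of $V$ works.

For large $n_0$, the slabs $|x_1-1/n|\le2\tau_n$ are disjoint and lie in $\{0<x_1<\frac12\}$. We have $|\nabla V_n|\le CA_n$ and $|\nabla^2V_n|\le CA_n\lambda_n$. Hence
$$|\nabla V(x+h)-\nabla V(x)|\le C\sup_nA_n\min(1,2^n|h|),$$
which gives (1.1). We also take $n_0$ so large that $|\nabla V|\le1/100$.

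### 5.2 Crossing one slab

Consider a trajectory whose velocity satisfies $|v-e_1|\le\frac13$ throughout. Just before slab $n$ it moves freely, along a line that projects to
$$x_2=y+w(x_1-1/n),\qquad w=v_2/v_1,\quad |w|\le\tfrac12 .$$
Let $\Theta_n=y+\tau_nw^2/2$. This is the maximum of $\phi_n$ on that line.

**Lemma 5.1.** *For $n>n_0$,*
$$\Theta_{n-1}=\Theta^0+\frac{\delta_n}{n(n-1)}\Big(b\,r_n^{1/2}\sin\big(\lambda_nr_n\Theta_n+\omega_n-\tfrac\pi4\big)+O(n^{-3})\Big),$$
*where $\Theta^0$ and $b\ge1$ depend only on $n$ and the incoming free motion. The implied constant is uniform.*

*Proof.* Drop the index $n$. We use van der Corput's lemma [18, Ch. VIII, §1.2]: if $|\ddot\psi|\ge\mu$ on an interval, then
$$\Big|\int he^{i\psi}\Big|\le C\mu^{-1/2}\Big(\sup|h|+\int|\dot h|\Big).$$

Let $x(t)$ be the trajectory and $x^0(t)$ the continuation of the incoming free motion. Work on the time interval of length $8\tau$ that begins on entering the slab. It covers the crossing of both curves and meets no other slab. Put $\psi=\phi(x)$ and $\psi^0=\phi(x^0)$. Then
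$$\ddot\psi=-\dot x_1^2/\tau+O(A)\le-c/\tau,\qquad\ddot\psi^0=-v_1^2/\tau .$$

Along $x(t)$, the force is a sum of terms $h(t)e^{\pm i\lambda r\psi}$, where $h$ has size and total variation $O(A)$. Van der Corput's lemma gives, throughout the interval,
$$|\dot x-\dot x^0|\le C\delta,\qquad|x-x^0|\le C\delta\tau .$$
Consequently $|\psi-\psi^0|\le C\delta\tau$ and $|\dot\psi-\dot\psi^0|\le C\delta$.

Let $u=(x_1-1/n)/\tau$, and define $u^0$ likewise. Since $\lambda\delta\tau=n^{-3}$, the function
$$\chi(u)e^{i\lambda r(\psi-\psi^0)}-\chi(u^0)$$
has size and total variation $O(n^{-3})$. A second application of van der Corput's lemma shows that the total change in $v_2$ is
$$\Delta v_2=Ar\int\chi(u^0)\sin(\lambda r\psi^0+\omega)\,dt+O(\delta n^{-3}).$$
Here $\psi^0=\Theta-\tau(u^0-w)^2/2$ and $dt=\tau\,du^0/v_1$. Since $\chi=1$ near $w$, the Fresnel integral and one integration by parts give
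$$\int\chi(u)e^{-i\mu(u-w)^2/2}\,du=(2\pi/\mu)^{1/2}e^{-i\pi/4}+O(1/\mu).$$
With $\mu=\lambda r\tau$, we obtain
$$\Delta v_2=\delta\Big((2\pi r)^{1/2}v_1^{-1}\sin\big(\lambda r\Theta+\omega-\tfrac\pi4\big)+O(n^{-3})\Big).$$

By conservation of energy, $v_1^2+v_2^2$ is the same on both sides of the slab. So the slope changes by
$$\Delta w=(1+w^2)v_1^{-1}\Delta v_2+O(\delta^2).$$
The outgoing line has height $y+O(\delta\tau)$ at $x_1=1/n$. Therefore
$$\Theta_{n-1}=\Theta^0+\frac{\Delta w}{n(n-1)}+O(\delta\tau),$$
where $\Theta^0$ is the value for the undeflected line. The lemma follows with $b=\sqrt{2\pi}\,(1+w^2)/v_1^2$. ∎

### 5.3 Pairs of trajectories separate

Let
$$U=\{|x+2e_1|<1,\ |v-e_1|<\tfrac1{10}\},\qquad\Omega=\{x_1>1,\ |v-e_1|<\tfrac14\}.$$
Every trajectory of $V$ or $V^N$ that starts in $U$ lies, at time $5$, in a fixed compact subset of $\Omega$.

**Lemma 5.2.** *Let $z,\tilde z\in U$ have free motions that cross $\{x_1=0\}$ at different values of $x_2$. Then, for $m\ge n_0$, their trajectories in the potential $V^N$ satisfy*
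$$\limsup_{N\to\infty}\ \mathbf P\big(\lambda_m|\Theta_m-\tilde\Theta_m|<1\big)\le Cm^{-1/2},$$
*with $C$ independent of $z,\tilde z$.*

*Proof.* As $N\to\infty$, the difference $\Theta_N-\tilde\Theta_N$ has a nonzero deterministic limit. So $\lambda_N|\Theta_N-\tilde\Theta_N|\ge1$ for large $N$.

Condition on the slabs with index greater than $n$, and suppose that $\lambda_n|\Theta_n-\tilde\Theta_n|\ge1$. We have $\lambda_{n-1}\delta_n/(n(n-1))\ge n^3/2$. By Lemma 5.1, the event $\lambda_{n-1}|\Theta_{n-1}-\tilde\Theta_{n-1}|<1$ therefore forces
$$\big|D+r_n^{1/2}\operatorname{Im}(e^{i(\omega_n-\pi/4)}Z)\big|\le Cn^{-3},\qquad Z=be^{i\lambda_nr_n\Theta_n}-\tilde be^{i\lambda_nr_n\tilde\Theta_n},$$
where $D$ is fixed by the conditioning.

For fixed $r_n$, this has probability at most $Cn^{-3/2}|Z|^{-1/2}$ in $\omega_n$. Moreover $|Z|\ge|\sin(\lambda_nr_n(\Theta_n-\tilde\Theta_n))|$, and $\int_1^2|\sin(\mu r)|^{-1/2}dr\le C$ for $|\mu|\ge1$. So the conditional probability is at most $Cn^{-3/2}$. Sum over $m<n\le N$. ∎

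### 5.4 Proof of (a)

Every $z'\in\Omega$ has a unique backward trajectory. Indeed, along any such trajectory $|v-e_1|<\frac13$, so it crosses $\{x_1=0\}$ once. The force is smooth for $x_1>0$ and vanishes for $x_1\le0$.

Let $\Pi_t(z')$ be the state at time $t\in[0,5]$ of the trajectory with state $z'$ at time $5$. Define $\Pi^N_t$ likewise for $V^N$. By uniqueness and the Arzelà–Ascoli theorem, $\Pi_t$ is continuous and $\Pi^N_t\to\Pi_t$ pointwise. The maps $\Pi^N_t$ preserve volume, so Fatou's lemma gives
$$(\Pi_t)_\#(\mathcal L|_\Omega)\le\mathcal L. \tag{5.1}$$

Put $\Pi=\Pi_0$ and $U'=\Pi^{-1}(U)$. For $f\in C_c(U)$, dominated convergence gives $\int_\Omega f\circ\Pi=\int f$. Thus $\Pi:U'\to U$ preserves measure. It remains to exclude atoms.

Regard $\Theta_m$ as a function of the final state $z'\in\Omega$. It is continuous, and it is the same for $V$ and for every $V^N$ with $N\ge m$. So
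$$\Delta_m=\{(z',\tilde z')\in\Omega^2:\ \lambda_m|\Theta_m(z')-\Theta_m(\tilde z')|<1\}$$
is an open neighbourhood of the diagonal $\Delta$.

Let $k_\varepsilon(z,\tilde z)$ be the indicator of $\{z,\tilde z\in U,\ |z-\tilde z|<\varepsilon\}$, divided by the volume of a ball of radius $\varepsilon$. Put
$$Y_{m,\varepsilon}=\iint_{\Delta_m}k_\varepsilon(\Pi z',\Pi\tilde z')\,dz'\,d\tilde z' .$$
Since $k_\varepsilon$ is lower semicontinuous, Fatou's lemma bounds $\mathbf EY_{m,\varepsilon}$ by the lower limit of the same expectation with $\Pi^N_0$ in place of $\Pi$. Change variables by $\Pi_0^N$ and use Lemma 5.2, which applies to a.e. pair. This gives
$$\mathbf EY_{m,\varepsilon}\le Cm^{-1/2}\iint k_\varepsilon\le Cm^{-1/2}.$$
By Fatou's lemma again, $\inf_m\liminf_{j\to\infty}Y_{m,1/j}=0$ almost surely. Fix a realization with this property.

We can write
$$Y_{m,\varepsilon}=\int_U(\nu_z\otimes\nu_z^\varepsilon)(\Delta_m)\,dz,\qquad\nu_z^\varepsilon=\int k_\varepsilon(z,\tilde z)\,\nu_{\tilde z}\,d\tilde z .$$
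By Lebesgue's differentiation theorem, $\nu^\varepsilon_z\rightharpoonup\nu_z$ for a.e. $z$. Since $\Delta_m$ is open and contains $\Delta$,
$$\int_U(\nu_z\otimes\nu_z)(\Delta)\,dz\le\inf_m\liminf_{j\to\infty}Y_{m,1/j}=0 .$$
So $\nu_z$ has no atoms for a.e. $z$.

### 5.5 Proof of (b)

The time-$5$ map of a regular Lagrangian flow would be a Borel map $\Psi$ with $\Pi\circ\Psi=\mathrm{id}$ a.e. on $U$. The Borel set $\{z'\in U':\Psi(\Pi z')=z'\}$ meets each fibre of $\Pi$ in at most one point. By (a), it is null. Yet $\Psi$ maps almost all of $U$ into it, which contradicts regularity.

Define the isometry $\mathcal T:L^2(U)\to L^2(U')$ by $\mathcal Tf=f\circ\Pi$. Its adjoint is $\mathcal T^*g(z)=\int g\,d\nu_z$. For bounded $g$ on $U'$, (5.1) shows that $(\Pi_t)_\#(g\mathcal L)$ is a bounded solution of (L). It equals $\mathcal T^*g$ at time $0$ and $g$ at time $5$.

Let $f_0$ be as in (b). Since the measures $\nu_z$ are not point masses, there is a coordinate function $\varphi$ such that
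$$g_0=(\mathcal Tf_0)\,(\varphi-\mathcal T\mathcal T^*\varphi)\ne0 .$$
We have $\mathcal T^*g_0=0$. For all small $s$, the final values $\mathcal Tf_0+sg_0\ge0$ give distinct solutions with datum $f_0$.

### 5.6 Proof of (c) and (d)

Let $f\ge0$ be bounded and supported in $U$, and let $f_t$ be any limit from Lemma 4.1. By Lemma 2.1 and (a), $f_5$ is concentrated on $U'$ and $\Pi_\#(f_5\mathcal L)=f\mathcal L$. Hence $\langle f_5,\mathcal Tf\rangle=\|f\|_2^2$. Since
$$\|\mathcal U_\hbar(5)f\|_2=\|\mathcal Tf\|_2=\|f\|_2,$$
we conclude that $\mathcal U_\hbar(5)f\to\mathcal Tf$ strongly.

The same two lemmas on the time interval $[-5,0]$ show that $\mathcal U_\hbar(-5)g\rightharpoonup\mathcal T^*g$ for bounded $g\ge0$ supported in $U'$. Both statements extend to $L^2$ by linearity and density. Taking $g=g_0$ completes (c).

By (4.1) and (c), for any wave packets and any $\varphi\in C_c^\infty$,
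$$\int\varphi\,d\mu^\hbar_{z,5}\ \rightharpoonup\ \int\varphi\,d\nu_z\qquad\text{weak-}*\text{ in }L^\infty(U).$$
If $\mu^{\hbar_j}_{z,5}$ converged to point masses on a set of positive measure, then $\nu_z$ would be a point mass at a.e. point of that set. This contradicts (a).

Finally, take any $z\in U$ with $\nu_z^\varepsilon\rightharpoonup\nu_z$. For small $\varepsilon$, the function $G_\hbar*k_\varepsilon(z,\cdot)$ is the Wigner function of a density matrix. By (c), its evolution at time $5$ converges as $\hbar\to0$ to $\mathcal Tk_\varepsilon(z,\cdot)$, which is the density of $\nu_z^\varepsilon$. Letting $\varepsilon=\varepsilon(\hbar)\to0$ slowly enough gives the last assertion of (d). ∎
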